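\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem*{spc}{Strong positivity conjecture}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\kk}{\Bbbk}
\numberwithin{equation}{section}

\title{Cluster algebras which are not Grothendieck rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We disprove the strong positivity conjecture of Fomin and Zelevinsky, according to which every cluster algebra has a basis that contains the cluster monomials and has non-negative structure constants. The counterexamples are the cluster algebras of closed surfaces of positive genus with at least three punctures, with arbitrary geometric coefficients, and all their quantizations. In particular, none of these algebras is the Grothendieck ring of a monoidal categorification. We also prove that the specialization at $t=1$ of these quantum cluster algebras is not commutative. This gives a negative answer to a question of Geiss, Leclerc and Schröer.
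\end{abstract}

\tableofcontents

\section{Introduction}

Let $\A$ be a cluster algebra of geometric type. Fomin and Zelevinsky \cite{FZ} introduced these algebras as a framework for dual canonical bases, and expected the positivity properties of such bases to hold in general. This expectation takes the following form (see \cite{Fom,FP}).

\begin{spc}
Every cluster algebra has an additive basis which contains the cluster monomials and has non-negative structure constants.
\end{spc}

We call such a basis \emph{positive}. Its existence implies that cluster variables have positive Laurent expansions. It is implied in turn by the existence of a \emph{monoidal categorification} in the sense of Hernandez--Leclerc \cite{HL}, that is, a realization of $\A$ as a Grothendieck ring in which cluster monomials are classes of simple objects.

The conjecture has been confirmed for many families. Kimura--Qin \cite{KQ} treated acyclic quivers, and Kang--Kashiwara--Kim--Oh \cite{KKKO} treated quantum unipotent coordinate rings of symmetric type. Further monoidal categorifications have appeared recently, for instance for certain Coulomb branches \cite{Liu}. The most general results come from the theta functions of Gross--Hacking--Keel--Kontsevich \cite{GHKK}, whose positivity in the skew-symmetric quantum case is due to Davison--Mandel \cite{DM}. For surfaces, theta functions correspond to the bracelets studied by Thurston \cite{Thu}, as shown by Mandel--Qin \cite{MQ}.

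However, theta functions span an algebra which can be larger than $\A$, typically the \emph{upper cluster algebra} $\U$. They settle the conjecture when their span is $\A$. Examples with $\A\neq\U$ are known, notably from closed surfaces \cite{BFZ,Lad,MW}, but this inequality does not prevent $\A$ from having a positive basis of its own. To our knowledge, no counterexample to the conjecture was known.

A second problem concerns the quantum cluster algebra $\A_t$ of Berenstein--Zelevinsky \cite{BZ}. There is a natural surjection
\begin{equation}\label{spec}
\A_t/(t^{1/2}-1)\A_t\longrightarrow \A .
\end{equation}
Geiss, Leclerc and Schröer \cite{GLS} pointed out that several authors had taken its injectivity for granted, and raised the question of whether it holds. They proved it when $\A=\U$ and $\A$ has a grading with finite-dimensional components. Davison--Mandel \cite{DM} removed the assumption on the grading in the skew-symmetric case. The general question remained open.

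In this paper we answer both problems in the negative. Let $S$ be a closed oriented surface of genus $g\geq 1$ with $n\geq 3$ punctures. We prove that no cluster algebra or quantum cluster algebra attached to $S$ has a positive basis (Theorem \ref{theomain}), and so none has a monoidal categorification (Corollary \ref{corcat}). We also prove that, for every quantization, the left-hand side of (\ref{spec}) is not commutative (Theorem \ref{theospec}). The frozen variables are arbitrary, and may be inverted or not. The smallest example has rank $9$. All these quivers are of finite mutation type, and their mutation classes admit maximal green sequences \cite{BM}.

One step below uses an argument of Bittmann \cite{Bit}. She defines a quantum Grothendieck ring as a quantum cluster algebra, and identifies some of its elements by combining positivity with \emph{thinness}: positivity confines an element to a short list of monomials, and a symmetry then fixes the coefficients. We use this argument in its original form to compute a commutator. Positivity similarly constrains the elements of a hypothetical positive basis. Those which occur in a certain product $E$ of two thin cluster variables are confined to eighteen monomials.

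The new ingredient fixes the coefficients of these monomials. For the grading by punctures, all elements of degree zero of the cluster algebra have a common critical locus (Proposition \ref{propcrit}). It follows that the only elements supported on the eighteen monomials are the multiples of $E$ (Proposition \ref{propext}). Finally, computing a product of three cluster variables in two ways gives a relation
\begin{equation}\label{relintro}
E_1^++E_1^-=E_2^++E_2^-
\end{equation}
between four products of this kind, and this is incompatible with a positive basis. Linear relations between indecomposable positive elements were found earlier, in rank two, by Lee--Li--Zelevinsky \cite{LLZ}. Relation (\ref{relintro}) is an obstruction because its terms are products of cluster variables.

The text is arranged as follows. Section \ref{sectcluster} fixes our conventions on cluster algebras, their quantizations and positive bases. Section \ref{sectsurf} recalls the description of cluster variables for surfaces and introduces the critical locus. The products $E$ are studied in Section \ref{sectext}. The two main theorems are proved in Sections \ref{sectpos} and \ref{sectspec}.

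\section{Cluster algebras, quantizations and positive bases}\label{sectcluster}

Throughout, $\kk$ is an integral domain of characteristic zero and $K$ is an algebraically closed field containing it.

\subsection{Cluster algebras}

Let $\tilde B=(b_{ij})$ be an $M\times N$ integer matrix, $M\geq N$, whose top $N\times N$ block $B$ is skew-symmetric. We impose no condition on its rank. The variables $x_1,\dots,x_N$ of the initial seed are mutable and $x_{N+1},\dots,x_M$ are frozen. Let $b^k$ be the $k$th column of $\tilde B$, and let $[\,\cdot\,]_+$ denote the componentwise positive part. Mutation in direction $k$ replaces $x_k$ by the variable $x_k'$ defined by
\begin{equation}
x_kx_k'=x^{[b^k]_+}+x^{[-b^k]_+}.
\end{equation}
The right-hand side is the \emph{exchange polynomial} of $x_k$.

The \emph{cluster algebra} $\A(\tilde B)$ is the $\kk$-algebra generated by the cluster variables of all seeds and by the frozen variables. One may also adjoin the inverses of the frozen variables; all our results hold for both conventions. A \emph{cluster monomial} is a monomial with non-negative exponents in the $M$ variables of one seed. By the Laurent phenomenon \cite{FZ}, each element of $\A(\tilde B)$ is a Laurent polynomial in the variables of any seed.

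We write $\A^\circ$ for the cluster algebra over $K$ with exchange matrix $B$ and no frozen variables. The next lemma is standard (see \cite{BFZ}).

\begin{lem}\label{lemdiv}
Let $f\in\A^\circ$, and let $x$ be a variable of some cluster. Write $f=\sum_j f_jx^j$, where the $f_j$ are Laurent polynomials in the other variables of this cluster. Then $f_{-1}$ is divisible by the exchange polynomial $R$ of $x$.
\end{lem}

\begin{proof}
One has $f=\sum_j f_jR^j(x')^{-j}$, and $f$ is a Laurent polynomial in the mutated cluster.
\end{proof}

\subsection{Quantum cluster algebras}

We follow \cite{BZ}. A skew-symmetric integral bilinear form $\Lambda$ on $\Z^M$ is \emph{compatible} with $\tilde B$ if there are positive integers $d_k$ such that
\begin{equation}\label{comp}
\Lambda(b^k,e)=d_k\,e_k\qquad(1\leq k\leq N,\ e=(e_1,\dots,e_M)\in\Z^M).
\end{equation}
The quantum torus of the seed has a $\kk[t^{\pm1/2}]$-basis $(X^e)_{e\in\Z^M}$, with product $X^eX^f=t^{\Lambda(e,f)/2}X^{e+f}$. If $\mathbf 1_k$ denotes the $k$th unit vector, mutation replaces $X_k=X^{\mathbf 1_k}$ by
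\begin{equation}\label{qmut}
X_k'=X^{-\mathbf 1_k+[b^k]_+}+X^{-\mathbf 1_k+[-b^k]_+}.
\end{equation}
It preserves compatibility. The \emph{quantum cluster algebra} $\A_t(\Lambda,\tilde B)$ is generated over $\kk[t^{\pm1/2}]$ by the quantum cluster variables and the frozen variables, with or without the inverses of the latter. It is contained in the quantum torus of every seed \cite[Corollary 5.2]{BZ}. In the quantum case, we call \emph{cluster monomials} all elements $t^{j/2}X^e$, with $j\in\Z$ and $e\in\N^M$, of all seeds.

\begin{ex}
Every $B$ can be quantized with principal coefficients, by taking
\[
\tilde B=\begin{pmatrix}B\\ I\end{pmatrix},\qquad
\Lambda=\begin{pmatrix}0&-I\\ I&-B\end{pmatrix}.
\]
\end{ex}

\subsection{Evaluation and thin cluster variables}

Let $\A$ be either $\A(\tilde B)$ or $\A_t(\Lambda,\tilde B)$. On the torus of any seed, consider the ring morphism which sends $t^{1/2}$ and all frozen variables to $1$. By induction on the exchange relations, it sends each cluster variable to the corresponding cluster variable of $\A^\circ$ (compare \cite[Lemma 3.3]{GLS}). It therefore restricts to a morphism
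\begin{equation}
\pi:\A\to\A^\circ,
\end{equation}
which does not depend on the seed.

We say that a cluster variable $Y$ is \emph{thin} in a given seed if all non-zero coefficients of the Laurent expansion of $\pi(Y)$ are equal to $1$. The following lemma is the argument of \cite[Section 8.1]{Bit}.

\begin{lem}\label{lemthin}
Let $Y$ be a quantum cluster variable which is thin in a given seed. Then $Y=\sum_{e\in\mathcal E}X^e$ in this seed, where $e\mapsto\pi(X^e)$ is a bijection from $\mathcal E$ to the set of monomials of $\pi(Y)$.
\end{lem}

\begin{proof}
Write $Y=\sum_e c_eX^e$. Since $B$ is skew-symmetric, all $c_e$ lie in $\N[t^{\pm1/2}]$ by Davison's positivity theorem \cite{Dav} (see also \cite{DM}). Hence each monomial of $\pi(Y)$ comes from exactly one $e$, and the corresponding $c_e$ is a power of $t^{1/2}$. The $c_e$ are invariant under $t^{1/2}\mapsto t^{-1/2}$ by \cite[Section 6]{BZ}, so this power is $1$.
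\end{proof}

\subsection{Positive bases}

In this subsection $\kk$ is a subring of $\R$, and $\A$ is a cluster algebra or a quantum cluster algebra.

\begin{defi}\label{defpos}
A \emph{positive basis} of $\A$ is a $\kk$-basis $\B$ which contains all cluster monomials, and such that the product of any two elements of $\B$ has non-negative coordinates in $\B$.
\end{defi}

\begin{rem}
This covers the usual variants. Suppose that a quantum cluster algebra has a $\Z[t^{\pm1/2}]$-basis which contains the $X^e$, $e\in\N^M$, of all seeds, with structure constants in $\N[t^{\pm1/2}]$. Multiplying it by all powers of $t^{1/2}$ gives a positive basis over $\Z$. Similarly, a classical basis over the ring of coefficients can be multiplied by all frozen monomials.
\end{rem}

The next observation is well known (see \cite{HL,LLRZ}).

\begin{lem}\label{lempos}
Let $\B$ be a positive basis and $\theta\in\B$. In every cluster, $\pi(\theta)$ is a non-zero Laurent polynomial with non-negative coefficients.
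\end{lem}

\begin{proof}
Fix a seed. There is a cluster monomial $Y$ of this seed such that $\theta Y$ is a $\kk$-linear combination of cluster monomials of the same seed. This is the expansion of $\theta Y$ in $\B$, so its coefficients are non-negative. Hence the Laurent expansion of $\theta$ has non-negative coefficients, and no cancellation occurs on applying $\pi$.
\end{proof}

\section{Surface data}\label{sectsurf}

From now on, $S$ is a closed connected oriented surface of genus $g\geq1$, and $P\subset S$ is a set of $n\geq3$ punctures.

\subsection{Triangulations and tagged arcs}

We use the terminology of Fomin--Shapiro--Thurston \cite{FST}. Arcs have their ends in $P$ and are taken up to isotopy. By a \emph{triangulation} we always mean an ideal triangulation without self-folded triangles. The quiver $Q_T$ of a triangulation $T$ has the $6g-6+3n$ arcs of $T$ as vertices. Each triangle contributes an oriented $3$-cycle, and $2$-cycles are then removed. A cluster algebra, classical or quantum, is \emph{of type $(S,P)$} if the block $B$ of one of its seeds is the matrix of some $Q_T$.

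A \emph{tagged arc} is an arc which does not cut out a once-punctured monogon, and each of whose ends is labelled \emph{plain} or \emph{notched}. The two ends of a loop must carry the same label.

\begin{theo}[\cite{FST,FT}]\label{theoFST}
The cluster variables of a cluster algebra of type $(S,P)$ are indexed by the tagged arcs, compatibly with $\pi$, in such a way that the following holds. Let $T$ be a triangulation and $P'\subset P$. Notch all ends at $P'$, and leave the other ends plain.
\begin{enumerate}
\item The resulting tagged arcs form a cluster, with quiver $Q_T$.
\item If the flip of an arc of $T$ gives another triangulation, this flip is the mutation at that arc.
\item Suppose that a puncture $p$ is incident to exactly two ends of arcs of $T$, belonging to $\alpha$ and $\beta$. Then mutation at $\alpha$ produces the arc $\beta$ with its label at $p$ changed.
\end{enumerate}
\end{theo}

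The same indexing applies to quantum cluster algebras, since quantization does not change the exchange graph \cite[Theorem 6.1]{BZ}.

\subsection{Horocycles and the grading}

We write $x_\gamma\in\A^\circ$ for the variable of a plain arc $\gamma$. Fomin--Thurston realize it as the lambda length of $\gamma$ on the decorated Teichmüller space. We need the following consequences of this realization (see also \cite{MSW}). Let $(\varepsilon_p)_{p\in P}$ be the standard basis of $\Z^P$.

\begin{prop}[\cite{FT}]\label{prophoro}
There are elements $h_p$, $p\in P$, of the fraction field of $\A^\circ$ with the following properties, for every triangulation $T$.
\begin{enumerate}
\item One has
\begin{equation}\label{corner}
h_p=\sum\frac{x_{\gamma''}}{x_\gamma\,x_{\gamma'}} .
\end{equation}
The sum runs over the corners at $p$ of the triangles of $T$. Here $\gamma,\gamma'$ are the sides adjacent to the corner and $\gamma''$ is the opposite side.
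\item The variable of a tagged arc with underlying arc $\gamma$ is the product of $x_\gamma$ with one factor $h_p$ for each notched end, where $p$ is the puncture at that end.
\item Grade the Laurent polynomial ring of $T$ by giving degree $\varepsilon_p+\varepsilon_q$ to each arc of $T$ with ends $p,q$. Then, for every plain arc $\gamma$ with ends $p,q$, the variable $x_\gamma$ is homogeneous of degree $\varepsilon_p+\varepsilon_q$.
\end{enumerate}
\end{prop}

Geometrically, $h_p$ is the length of the horocycle at $p$. Notching replaces this horocycle by the one of length $h_p^{-1}$, and the grading records the effect of rescaling the horocycles.

By (\ref{corner}), $h_p$ has degree $-2\varepsilon_p$. Thus all cluster variables are homogeneous: a plain end at $p$ contributes $\varepsilon_p$ to the degree, and a notched end contributes $-\varepsilon_p$.

\subsection{A common critical locus}

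For a triangulation $T$, we view the elements of $\A^\circ$ and the $h_p$ as functions on the torus $(K^\times)^T$. Define
\begin{equation}
Z_T:=\{z\in(K^\times)^T\mid h_p(z)=0\text{ for all }p\in P\}.
\end{equation}

\begin{prop}\label{propcrit}
If $f\in\A^\circ$ is homogeneous of degree $0$, then all first partial derivatives of $f$ vanish on $Z_T$.
\end{prop}

\begin{proof}
Since cluster variables are homogeneous, $f$ is a linear combination of $1$ and of products of cluster variables of total degree $0$. Consider such a product, with $j\geq 1$ factors.

No cluster variable has degree $0$. Indeed, either its ends lie at different punctures, or they lie at the same puncture and carry the same label. Hence $j\geq2$. As the total degree is $0$, exactly $j$ of the $2j$ ends are notched. By Proposition \ref{prophoro}, the product therefore lies in the square of the ideal $(h_p\mid p\in P)$ of the Laurent polynomial ring of $T$. The Leibniz rule gives the result.
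\end{proof}

\begin{rem}
Gradings were used in \cite{BFZ,Lad} to show that $\A\neq\U$ for once-punctured closed surfaces. In that case all cluster variables have positive degree. Here degrees of both signs occur, and the part of degree zero is large.
\end{rem}

\section{Extremal products}\label{sectext}

\subsection{Non-separating pairs}

\begin{defi}
A \emph{non-separating pair} is a pair of arcs $(\alpha,\beta)$, joining the same two distinct punctures $p$ and $q$, whose union is a non-separating simple closed curve in $S$. For such a pair, we set
\begin{equation}
E(\alpha,\beta):=x_\alpha x_\beta h_ph_q=(x_\alpha h_q)(x_\beta h_p)\in\A^\circ.
\end{equation}
\end{defi}

This element has degree $0$. It is the product of two cluster variables, those of $\alpha$ notched at $q$ and of $\beta$ notched at $p$.

\subsection{An adapted triangulation}\label{sectT}

Fix a non-separating pair $(\alpha,\beta)$. We construct a triangulation $T=T(\alpha,\beta)$ in three steps.

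\begin{enumerate}
\item Let $\lambda_+,\lambda_-$ be the two loops at $q$ which follow $\alpha\cup\beta$ and pass on either side of $p$. They bound a digon, which $\alpha$ and $\beta$ cut into two triangles. Since $\alpha\cup\beta$ is non-separating, the complement of this digon is connected. It has genus $g-1$, two boundary circles $\lambda_\pm$, and $n-2\geq1$ punctures.

\item Choose one of these punctures, $r$, and join it to the two boundary circles by paths which meet only at $r$. Let $\mu_\pm$ be the loop at $r$ which runs along one path, around $\lambda_\pm$, and back. The loops $\lambda_\pm$ and $\mu_\pm$ bound an annulus without punctures. We cut this annulus into two triangles by two arcs from $q$ to $r$.

\item The remaining surface has genus $g-1$ and $n-3$ punctures $r_1,\dots,r_{n-3}$. Its boundary is a digon with sides $\mu_+,\mu_-$. Choose loops $\nu_0=\mu_+,\nu_1,\dots,\nu_{n-3}$ at $r$ such that $\nu_{j-1}$ and $\nu_j$ bound a digon with the single puncture $r_j$. Join $r_j$ to both vertices of this digon.

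If $g=1$, then $\nu_{n-3}=\mu_-$ and the triangulation is complete. If $g\geq2$, then $\mu_-$ is different from all the $\nu_j$. The arcs $\nu_{n-3}$ and $\mu_-$ then bound a surface $S'$ of genus $g-1$ without punctures, which we triangulate arbitrarily.
\end{enumerate}

We denote by $a,b,l_\pm,m_\pm,w_j$ the variables of $\alpha,\beta,\lambda_\pm,\mu_\pm,\nu_j$. We denote by $u_\pm,v_\pm$ those of the two arcs in the annulus bounded by $\lambda_\pm$ and $\mu_\pm$. After exchanging the names $u_\pm$ and $v_\pm$ if necessary, the exchange relations at these arcs include
\begin{equation}\label{exch}
\begin{gathered}
aa'=bb'=l_++l_-,\qquad l_\pm l_\pm'=au_\pm+bv_\pm,\\
u_\pm u_\pm'=v_\pm^2+l_\pm m_\pm,\qquad v_\pm v_\pm'=u_\pm^2+l_\pm m_\pm .
\end{gathered}
\end{equation}
Introduce the notations
\[
\sigma=l_++l_-,\qquad \rho=\frac{l_+}{l_-},\qquad \tau=\frac ab+\frac ba,
\]
\[
k_\pm=\frac{u_\pm}{v_\pm}+\frac{v_\pm}{u_\pm}+\frac{l_\pm m_\pm}{u_\pm v_\pm},\qquad
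H_\pm=\frac{k_\pm+\tau}{l_\pm}.
\]
The triangles incident to $p$ or $q$ have sides $(l_\pm,a,b)$, $(l_\pm,u_\pm,v_\pm)$ and $(m_\pm,u_\pm,v_\pm)$. Formula (\ref{corner}) gives
\begin{equation}\label{hpq}
h_p=\frac{\sigma}{ab},\qquad h_q=H_++H_- .
\end{equation}
Let $a_j,b_j$ be the variables of the two arcs at $r_j$. The same formula gives
\begin{equation}\label{hr}
\begin{aligned}
h_{r_j}&=\frac{w_{j-1}+w_j}{a_jb_j},\\
h_r&=\frac{k_+}{m_+}+\frac{k_-}{m_-}
+\sum_{j=1}^{n-3}\Bigl(\frac{a_j}{b_j}+\frac{b_j}{a_j}\Bigr)\Bigl(\frac1{w_{j-1}}+\frac1{w_j}\Bigr)+h',
\end{aligned}
\end{equation}
where $h'$ is the contribution of the triangles of $S'$, and $h'=0$ if $g=1$.

By (\ref{hpq}), the two cluster variables $ah_q$ and $bh_p$ are thin in $T$. They have ten and two monomials respectively. Their product is
\begin{equation}\label{E}
E(\alpha,\beta)=\sigma(H_++H_-)=(1+\rho^{-1})k_++(1+\rho)k_-+(\rho^{-1}+2+\rho)\tau ,
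\end{equation}
which has eighteen distinct monomials.

\begin{ex}\label{extorus}
Let $g=1$ and $n=3$, so that $m_+=m_-=:m$. Up to reversal of all arrows, $Q_T$ is the quiver on nine vertices with arrows
\[
\begin{gathered}
l_+\to a\to l_-\to b\to l_+,\\
u_+\rightrightarrows v_+,\qquad v_+\to l_+\to u_+,\qquad v_+\to m\to u_+,\\
v_-\rightrightarrows u_-,\qquad u_-\to l_-\to v_-,\qquad u_-\to m\to v_- .
\end{gathered}
\]
In this case $h_r=(k_++k_-)/m$.
\end{ex}

\begin{lem}\label{lempoint}
There is a point $z\in Z_T$ such that $H_+(z)\neq0$.
\end{lem}

\begin{proof}
Put $l_+=1$, $l_-=-1$ and $w_j=(-1)^j$. Give the value $1$ to all remaining variables other than $a,b,u_\pm,v_\pm$. Then $h_p$, all the $h_{r_j}$, and the sum over $j$ in (\ref{hr}) vanish. The value of $h'$ is now fixed, and we let $\kappa=-h'/2$.

Next, choose non-zero $u_\pm,v_\pm$ such that $k_+=k_-=\kappa$. To do so, fix the ratio $u_\pm/v_\pm=c$ with $c+c^{-1}\neq\kappa$, and solve for the product $u_\pm v_\pm$. Finally, choose non-zero $a,b$ such that $\tau\neq-\kappa$.

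We get $H_+=-H_-=\kappa+\tau\neq0$, so that $h_q=0$. If $g=1$, then $\kappa=h'=0$ and $h_r=0$. If $g\geq2$, then $m_+=m_-=1$ and $h_r=2\kappa+h'=0$.
\end{proof}

\begin{ex}
In Example \ref{extorus}, one can take $a=b=m=l_+=1$, $l_-=-1$, $u_+=v_+=\sqrt{-1/2}$ and $u_-=v_-=\sqrt{1/2}$.
\end{ex}

\subsection{Extremality}

\begin{prop}\label{propext}
Let $(\alpha,\beta)$ be a non-separating pair and $f\in\A^\circ$. Suppose that, in the cluster $T(\alpha,\beta)$, every monomial of $f$ is a monomial of $E(\alpha,\beta)$. Then $f$ is a scalar multiple of $E(\alpha,\beta)$.
\end{prop}

\begin{proof}
We first apply Lemma \ref{lemdiv} to the exchange relations (\ref{exch}). By (\ref{E}), the sum of the terms of $f$ which involve $u_+$ or $v_+$ is
\[
F_1\frac{u_+}{v_+}+F_2\frac{v_+}{u_+}+F_3\frac{l_+m_+}{u_+v_+},
\qquad F_1,F_2,F_3\in K+K\rho^{-1}.
\]
The coefficient of $u_+^{-1}$ is $(F_2v_+^2+F_3l_+m_+)/v_+$. It is divisible by $v_+^2+l_+m_+$, so $F_2=F_3$. In the same way, the coefficient of $v_+^{-1}$ gives $F_1=F_3$. The same argument applies to $u_-$ and $v_-$. Hence
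\[
f=(c_++c_+'\rho^{-1})k_++(c_-+c_-'\rho)k_-+F(\rho)\frac ab+G(\rho)\frac ba,
\]
with scalars $c_\pm,c'_\pm$, and with
\[
F(\rho)=\varphi_{-1}\rho^{-1}+\varphi_0+\varphi_1\rho,\qquad
G(\rho)=\psi_{-1}\rho^{-1}+\psi_0+\psi_1\rho .
\]

The coefficient of $l_+^{-1}$ in $f$ is
\[
l_-\Bigl(c_+'\Bigl(\frac{u_+}{v_+}+\frac{v_+}{u_+}\Bigr)+\varphi_{-1}\frac ab+\psi_{-1}\frac ba\Bigr).
\]
It must vanish when $a/b=-v_+/u_+$, so $\varphi_{-1}=\psi_{-1}=c_+'$. Likewise, the coefficient of $l_-^{-1}$ gives $\varphi_1=\psi_1=c_-'$.

The coefficients of $b^{-1}$ and $a^{-1}$ are $aF(\rho)$ and $bG(\rho)$. Both are divisible by $l_++l_-$, so $F(-1)=G(-1)=0$. Thus $F=G=c'_+(1+\rho^{-1})+c'_-(1+\rho)$. Since $\sigma H_\pm=(1+\rho^{\mp1})(k_\pm+\tau)$, we obtain
\begin{equation}\label{four}
f=(c_+-c_+')k_++(c_--c_-')k_-+\sigma\,(c_+'H_++c_-'H_-).
\end{equation}

We now use the critical locus. Let $z$ be the point of Lemma \ref{lempoint}, and note that $\sigma(z)=0$. As $f$ has degree $0$, Proposition \ref{propcrit} shows that its partial derivatives vanish at $z$.

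Consider the derivation $D_\pm=u_\pm\partial/\partial u_\pm+v_\pm\partial/\partial v_\pm$. It kills $\sigma$ and $k_\mp$, whereas
\[
D_\pm k_\pm=-\frac{2\,l_\pm m_\pm}{u_\pm v_\pm}
\]
vanishes nowhere on the torus. Applying $D_\pm$ to (\ref{four}) and evaluating at $z$ gives $c_\pm=c_\pm'$. Hence $f=\sigma(c_+H_++c_-H_-)$.

Finally, since $H_+(z)+H_-(z)=h_q(z)=0$,
\[
0=\frac{\partial f}{\partial l_+}(z)=c_+H_+(z)+c_-H_-(z)=(c_+-c_-)H_+(z).
\]
Therefore $c_+=c_-$ and $f=c_+E(\alpha,\beta)$.
\end{proof}

\begin{rem}
Up to (\ref{four}), the proof uses only the Laurent phenomenon, and so it applies to the upper cluster algebra. The four parameters correspond to the four closed curves obtained by pushing $\alpha\cup\beta$ off $p$ and $q$. It is Proposition \ref{propcrit} which distinguishes the cluster algebra from the upper one.
\end{rem}

\section{Failure of strong positivity}\label{sectpos}

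In this section, $\A$ is any cluster algebra or quantum cluster algebra of type $(S,P)$.

\subsection{A relation between four products}

Choose an oriented non-separating simple closed curve which passes through exactly three punctures $p_1,p_2,p_3$, in this order. Indices are taken modulo $3$. Let $\gamma_i$ be the part of the curve from $p_i$ to $p_{i+1}$. Let $\delta_i^+$ and $\delta_i^-$ be the arcs from $p_i$ to $p_{i+2}$ which follow $\gamma_i$ and then $\gamma_{i+1}$, passing to the left and to the right of $p_{i+1}$ respectively.

Tag each of these oriented arcs plain at its initial end and notched at its final end. Let $\xi_i$ and $\eta_i^\pm$ be the cluster variables of $\A$ attached in this way to $\gamma_i$ and $\delta_i^\pm$.

Let $\lambda_i^+$ (resp.\ $\lambda_i^-$) be the loop at $p_i$ which follows the whole curve, passing to the left (resp.\ right) of the two other punctures. The digon bounded by $\lambda_i^+$ and $\lambda_i^-$ is the union of four triangles, with sides
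\begin{equation}\label{triangles}
(\gamma_i,\gamma_{i+1},\delta_i^\pm)\qquad\text{and}\qquad(\delta_i^\pm,\gamma_{i+2},\lambda_i^\pm).
\end{equation}
Complete these triangles to a triangulation $T_i$. For instance, triangulate the complement of the digon while ignoring its punctures, and then insert these punctures one at a time as trivalent vertices.

\begin{lem}\label{lemexch}
One has $\xi_i\xi_{i+1}=Y_i^++Y_i^-$, where $Y_i^\pm$ is a cluster monomial such that $\pi(Y_i^\pm)=\pi(\eta_i^\pm)$.
\end{lem}

\begin{proof}
Notch all ends of $T_i$ at $p_{i+2}$. By Theorem \ref{theoFST}, this gives a cluster which contains $\xi_{i+1}$, $\eta_i^+$ and $\eta_i^-$. The puncture $p_{i+1}$ is incident only to $\gamma_i$ and $\gamma_{i+1}$, so mutation at $\xi_{i+1}$ produces $\xi_i$.

In $Q_{T_i}$, the two arrows between $\gamma_i$ and $\gamma_{i+1}$ cancel. The vertex $\gamma_{i+1}$ is left with one incoming and one outgoing arrow, which join it to $\delta_i^+$ and $\delta_i^-$. The two terms of the exchange relation are therefore $\eta_i^+$ and $\eta_i^-$, multiplied by frozen variables and powers of $t^{1/2}$.
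\end{proof}

Computing $\xi_1\xi_2\xi_3$ in two ways, we obtain the following relation in $\A$:
\begin{equation}\label{rel}
Y_1^+\xi_3+Y_1^-\xi_3=\xi_1Y_2^++\xi_1Y_2^- .
\end{equation}
Each $(\delta_i^\pm,\gamma_{i+2})$ is a non-separating pair. Put $E_i^\pm:=E(\delta_i^\pm,\gamma_{i+2})$. By Proposition \ref{prophoro},
\begin{equation}\label{piE}
\pi(Y_1^\pm\xi_3)=E_1^\pm,\qquad \pi(\xi_1Y_2^\pm)=E_2^\pm .
\end{equation}

\begin{lem}\label{lemdistinct}
The element $E_1^+$ is proportional neither to $E_2^+$ nor to $E_2^-$.
\end{lem}

\begin{proof}
We work in the cluster $T_1$. Let $x_i$, $y_\pm$ and $l_\pm$ be the variables of the plain arcs $\gamma_i$, $\delta_1^\pm$ and $\lambda_1^\pm$. The flip of $\delta_1^\pm$ is $\delta_2^\pm$, whose variable is therefore
\[
s_\pm=\frac{x_1x_3+x_2l_\pm}{y_\pm}.
\]
From (\ref{corner}) and (\ref{triangles}), we get
\[
h_{p_2}=\frac{y_++y_-}{x_1x_2},\qquad
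h_{p_3}=\sum_\pm\Bigl(\frac{x_1}{x_2y_\pm}+\frac{l_\pm}{x_3y_\pm}\Bigr)=\frac{s_++s_-}{x_2x_3}.
\]
Hence
\[
E_1^\pm=\frac{h_{p_1}}{x_2}\;y_\pm(s_++s_-),\qquad
E_2^\pm=\frac{h_{p_1}}{x_2}\;(y_++y_-)s_\pm .
\]
Since $l_+$ and $l_-$ are distinct variables of the cluster, $y_+,y_-,s_+,s_-$ are algebraically independent. The claim follows.
\end{proof}

\subsection{Non-existence of positive bases}

\begin{theo}\label{theomain}
Let $S$ be a closed oriented surface of genus $g\geq1$, with a set $P$ of $n\geq3$ punctures, and let $\kk$ be a subring of $\R$. Then no cluster algebra and no quantum cluster algebra of type $(S,P)$ over $\kk$ has a positive basis. In particular, the strong positivity conjecture is false.
\end{theo}

\begin{proof}
Suppose that $\B$ is a positive basis of $\A$. Each of the four terms of (\ref{rel}) is a product of two cluster monomials, so it has non-negative coordinates in $\B$.

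Consider one of these terms, and write it as $\sum_\theta c_\theta\theta$ with $\theta\in\B$ and $c_\theta>0$. By (\ref{piE}), one has
\[
\sum_\theta c_\theta\,\pi(\theta)=E(\alpha,\beta)
\]
for the corresponding non-separating pair $(\alpha,\beta)$. By Lemma \ref{lempos}, each $\pi(\theta)$ is non-zero and has non-negative coefficients in the cluster $T(\alpha,\beta)$. Hence every monomial of $\pi(\theta)$ is a monomial of $E(\alpha,\beta)$. As $\pi(\theta)\in\A^\circ$, Proposition \ref{propext} shows that $\pi(\theta)$ is a non-zero multiple of $E(\alpha,\beta)$.

Now let $\theta\in\B$ occur in $Y_1^+\xi_3$. There is no cancellation on the left-hand side of (\ref{rel}), so $\theta$ also occurs in $\xi_1Y_2^+$ or in $\xi_1Y_2^-$. Then $\pi(\theta)$ is a non-zero multiple of $E_1^+$, and also of $E_2^+$ or of $E_2^-$. This contradicts Lemma \ref{lemdistinct}.
\end{proof}

\begin{cor}\label{corcat}
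Let $\kk=\Z$ and let $\A$ be as in Theorem \ref{theomain}. There is no abelian monoidal category $\mathcal C$, with objects of finite length and biexact tensor product, admitting a ring isomorphism $K_0(\mathcal C)\simeq\A$ under which all cluster monomials are classes of simple objects.
\end{cor}

\begin{proof}
The classes of the simple objects would form a positive basis.
\end{proof}

In the quantum case, this includes graded categories in which $t^{1/2}$ is the class of a shift of the unit object.

\begin{rem}
These results concern the algebra generated by the cluster variables, as in the statement of the conjecture. They do not exclude positive bases or categorifications of larger algebras, such as $\U$, and they are consistent with \cite{GHKK,DM,MQ}. Our argument says nothing about closed surfaces with one or two punctures.
\end{rem}

\section{Failure of specialization}\label{sectspec}

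\subsection{A commutator}

Here $\kk$ is again any integral domain of characteristic zero. This covers the setting of \cite{BZ}, where $\kk=\Z$, and that of \cite{GLS}, where $\kk$ is a field.

\begin{theo}\label{theospec}
Let $\A_t=\A_t(\Lambda,\tilde B)$ be a quantum cluster algebra of type $(S,P)$, with $g\geq1$ and $n\geq3$. Then $\A_t/(t^{1/2}-1)\A_t$ is not commutative. In particular, it is not isomorphic to $\A(\tilde B)$.
\end{theo}

\begin{proof}
Let $(\alpha,\beta)$ be a non-separating pair. We work in the quantum seed of $T(\alpha,\beta)$, whose compatible pair we still denote by $(\Lambda,\tilde B)$, and we keep the notations of Section \ref{sectT}. Let $Y$ and $Y'$ be the quantum cluster variables of $\alpha$ notched at $q$ and of $\beta$ notched at $p$.

By Theorem \ref{theoFST}, $Y'$ is obtained by mutation at $\alpha$. So (\ref{qmut}) and (\ref{exch}) give
\[
Y'=X^{f_+}+X^{f_-},\qquad \pi(X^{f_\pm})=\frac{l_\pm}{a},
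\]
where $f_+-f_-$ is, up to sign, the column $b^\alpha$ of $\tilde B$.

The variable $Y$ is thin, with $\pi(Y)=a(H_++H_-)$. By Lemma \ref{lemthin}, $Y=\sum_{e\in\mathcal E}X^e$, where $\mathcal E$ is in bijection with the ten monomials of $a(H_++H_-)$.

Write $[j]=(t^{j/2}-t^{-j/2})/(t^{1/2}-t^{-1/2})$ for $j\in\Z$. In the quantum torus,
\begin{equation}\label{W}
YY'-Y'Y=(t^{1/2}-t^{-1/2})\,W,\qquad
W:=\sum_{e\in\mathcal E}\sum_\pm\,[\Lambda(e,f_\pm)]\,X^{e+f_\pm}.
\end{equation}
Let us compare the evaluations
\[
\pi(W)=\sum_{e,\pm}\Lambda(e,f_\pm)\,\pi(X^{e+f_\pm}),\qquad
E(\alpha,\beta)=\sum_{e,\pm}\pi(X^{e+f_\pm}).
\]
Every monomial of $\pi(W)$ is a monomial of $E(\alpha,\beta)$.

Let $e\in\mathcal E$ correspond to the monomial $au_+/(v_+l_+)$, so that $e_\alpha=1$. Then
\[
\pi(X^{e+f_+})=\frac{u_+}{v_+},\qquad \pi(X^{e+f_-})=\rho^{-1}\frac{u_+}{v_+}.
\]
By (\ref{E}), both monomials have coefficient $1$ in $E(\alpha,\beta)$, so each comes from a single term of the double sum. Their coefficients in $\pi(W)$ are therefore $\Lambda(e,f_+)$ and $\Lambda(e,f_-)$. By the compatibility condition (\ref{comp}),
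\[
|\Lambda(e,f_+)-\Lambda(e,f_-)|=|\Lambda(b^\alpha,e)|=d_\alpha\neq0 .
\]
Thus $\pi(W)$ is not a scalar multiple of $E(\alpha,\beta)$. Proposition \ref{propext} gives
\begin{equation}\label{notin}
\pi(W)\notin\A^\circ .
\end{equation}

Suppose now that $YY'-Y'Y=(t^{1/2}-1)W'$ with $W'\in\A_t$. The quantum torus is torsion-free over $\kk[t^{\pm1/2}]$, so $W'=(1+t^{-1/2})W$. Then $2\pi(W)=\pi(W')\in\A^\circ$, which contradicts (\ref{notin}). Hence the classes of $Y$ and $Y'$ in $\A_t/(t^{1/2}-1)\A_t$ do not commute.
\end{proof}

\subsection{The Poisson bracket}

A compatible pair $(\Lambda,\tilde B)$ defines a Poisson bracket $\{x^e,x^f\}=\Lambda(e,f)x^{e+f}$ on the fraction field of $\A(\tilde B)$. This bracket has the same form in every seed \cite{GSV}. It therefore preserves the upper cluster algebra $\U(\tilde B)$, which is the intersection of the Laurent polynomial rings of all seeds.

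\begin{cor}
Let $(\Lambda,\tilde B)$ be a compatible pair of type $(S,P)$. Then $\A(\tilde B)$ is not closed under the Poisson bracket. In particular $\A(\tilde B)\neq\U(\tilde B)$, even over a field of characteristic zero and with the frozen variables inverted.
\end{cor}

\begin{proof}
Let $y,y'\in\A(\tilde B)$ be the values of $Y,Y'$ at $t^{1/2}=1$. By (\ref{W}), $\{y,y'\}$ is the value of $W$ at $t^{1/2}=1$. If it belonged to $\A(\tilde B)$, then $\pi(W)$ would belong to $\A^\circ$, contrary to (\ref{notin}).
\end{proof}

For trivial coefficients over $\Z$, the inequality $\A\neq\U$ for these surfaces appears in the work of Moon--Wong \cite{MW}, with a different method.

\end{document}
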